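# Birational geometry of all smooth Fano complete intersections of index two in large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^{n+k}$ be any smooth complex Fano complete intersection of index two, codimension $k$ and dimension $n\ge 400k$. We prove that every rational fibration of $X$ into varieties of negative Kodaira dimension is a pencil of hyperplane sections, and we determine the Mori fibre structures of $X$. In particular, $X$ is not rational and $\operatorname{Bir}X=\operatorname{Aut}X$.

## 1. Introduction

Throughout, $X\subset\mathbb P=\mathbb P^{n+k}$ is a smooth complex complete intersection of $k\ge1$ hypersurfaces of degree at least two. We write $H$ for the hyperplane class and assume
$$-K_X=2H,\qquad n=\dim X\ge 400k .$$
A linear subspace $\Lambda\subset\mathbb P$ of codimension two defines a projection $\pi_\Lambda\colon X\dashrightarrow\mathbb P^1$.

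**Main Theorem.**

1. *Let $f\colon X\dashrightarrow T$ be dominant, with $\dim T>0$. Suppose that its general fibre is irreducible and has Kodaira dimension $-\infty$. Then $f$ is some $\pi_\Lambda$ followed by a birational map $\mathbb P^1\dashrightarrow T$.*
2. *Let $\chi\colon X\dashrightarrow X'$ be a birational map to a Mori fibre space $X'\to T$. If $T$ is a point, then $\chi$ is an isomorphism. Otherwise $T\cong\mathbb P^1$, and $\chi$ maps the generic fibre of some $\pi_\Lambda$ isomorphically onto that of $X'\to T$.*

*In particular, $X$ is not rational, is not birational to a conic bundle, and satisfies $\operatorname{Bir}X=\operatorname{Aut}X$.*

For $k=1$ this covers every smooth hypersurface of degree $n$ in $\mathbb P^{n+1}$ with $n\ge400$, for example the Fermat hypersurface.

### Previous results

In index one, every smooth hypersurface of dimension at least three is birationally superrigid, by de Fernex [dF]. So is every smooth complete intersection with $n\ge10k$, by Zhuang [Z]. The appendix to [Z], by Stibitz and Zhuang, proves a conditional superrigidity statement in higher index, which does not decide rationality.

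In index two, Pukhlikov classified the rationally connected fibrations of a *Zariski general hypersurface* of dimension at least 16 [P4]. He later allowed some quadratic singularities [P5]. These theorems require regularity conditions at every point. The proof in [P5] uses that every hyperplane section has global log canonical threshold one. This fails for the Fermat hypersurface, some of whose hyperplane sections are cones.

Degeneration methods prove irrationality of *very general* members in much wider ranges [K1, Sch, NO]. Quantum cohomology has recently given irrationality of every smooth member of several families of fourfolds and fivefolds [CHL, BGKM]. The question of which multidegrees have only irrational smooth members is raised in [CCKKM].

### What is new

The Main Theorem has no generality assumption and holds in every codimension. To my knowledge, even the irrationality of all smooth members was unknown for these families, and for $k\ge2$ the classification was unknown for the general member. The constant 400 is not optimised. We do not treat smaller dimensions or index greater than two.

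### Method

We start from the key idea of Pukhlikov's paper [P3] on index one. There, the "$8n^2$-inequality" attaches to a bad singularity of a mobile system an infinitely near linear subspace of codimension two. One then cuts by a hyperplane containing that subspace. In [P3] this is done at one point, and the argument ends with hypertangent divisors, which require generality.

We show that along a subvariety of dimension at least $2k+2$, these infinitely near subspaces all come from *one* linear subspace of $\mathbb P$. A single hyperplane then works along the whole subvariety, and no generality is needed (§§3–4). The resulting gain in the log canonical threshold lets us exclude the remaining centres by a variant of Zhuang's multiplier ideal argument (§5). In §6 we prove a relative version of that argument. It handles the arbitrarily singular members of a pencil of hyperplane sections.

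## 2. Notation and known tools

A *valuation* means $v=\operatorname{ord}_G$, where $G$ is a prime divisor on a smooth birational model. We write $A(v)$ for its log discrepancy and $a(v)=A(v)-1$. On a smooth variety, $A(v)$ is at least the codimension of the centre.

A linear system is *mobile* if it has no fixed divisor. For $M=\frac1m\Sigma$, orders and multiplicities of $M$ are those of a general member of $\Sigma$, divided by $m$. If $\Sigma=\langle D_1,D_2\rangle$ is a mobile pencil, put $M^2=\frac1{m^2}D_1\cdot D_2$. Tangent spaces $T_bX$ are embedded projective tangent spaces.

We use inversion of adjunction, semicontinuity of log canonical thresholds, Howald's formula for monomial ideals, and Nadel vanishing, including its relative form [KM, L]. We also use the following facts.

**(F1) Transversality.** A linear subspace of codimension $c\ge 1$ meets $X$ transversally outside a set of dimension at most $c-1$. Indeed, $N_{X/\mathbb P}(-1)$ is ample, so the conormal variety of $X$ is finite over the dual projective space.

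Hence every hyperplane section has isolated singularities, and its class group is $\mathbb ZH$ by Grothendieck's theorems. For $\Lambda$ of codimension two, $X_\Lambda=X\cap\Lambda$ is integral and its singular locus has dimension at most one.

**(F2) Multiplicities** (Pukhlikov, Cheltsov, Suzuki; see [Su, Proposition 2.1]). Let $\alpha$ be an effective $\mathbb Q$-cycle of codimension $c$ on $X$, rationally equivalent to $zH^c$. Then $\operatorname{mult}_B\alpha\le z$ for every subvariety $B$ with $\dim B\ge ck$.

**(F3) Counting multiplicities** ([P1], [P2, Chapter 2]). Let $M$ be a positive rational multiple of a mobile pencil on a smooth variety, and let $v$ be an exceptional valuation. Blow up the successive centres $B_0,\dots,B_{r-1}$ of $v$ until $v$ appears as a divisor. Let $B_0,\dots,B_{r_0-1}$ be the centres of codimension at least three.

Let $p_i$ be the value of $v$ on the exceptional divisor of the $i$-th blow-up. Let $\nu_i$, and $z_i$ for $i\le r_0$, be the multiplicities along $B_{i-1}$ of the strict transforms of $M$ and of $M^2$. Both sequences are non-increasing. Put $S=\sum p_i$ and $S_0=\sum_{i\le r_0}p_i$. Then
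$$v(M)=\sum p_i\nu_i,\qquad a(v)\ge S+S_0,$$
and $p_1\le S/2$ if $r\ge2$. If $r_0\ge1$, then
$$\sum_{i\le r}p_i\nu_i^2\le\sum_{i\le r_0}p_iz_i,\qquad\text{hence}\qquad v(M)^2\le S\sum_{i\le r_0}p_iz_i. \tag{1}$$
In particular, $v(M)\le\nu_1a(v)$ always holds, and $2v(M)\le\sqrt{z_1}\,a(v)$ if $r_0\ge1$.

**(F4) Noether–Fano inequality** (see [Co]). Let $V$ be a terminal $\mathbb Q$-factorial Fano variety of Picard number one over a field of characteristic zero. Let $V\dashrightarrow X'$ be a birational map to a Mori fibre space which is not an isomorphism. Then there is a mobile system $\Sigma$ with $s\Sigma\sim_{\mathbb Q}-K_V$ such that $(V,s\Sigma)$ is not canonical. If the base of $X'$ is a point, $\Sigma$ can be taken to be the transform of a very ample system $|-m_0K_{X'}|$.

**(F5) Shrinking a centre.** Let $v=\operatorname{ord}_G$. Let $\Theta$ be a general member of a free linear system that is non-constant on the centre of $v$. For $q\ge1$, let $v_q$ be the monomial valuation with weights $(q,1)$ along a component of the intersection of $G$ with the pull-back of $\Theta$.

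The centre of $v_q$ is a component of the intersection of $\Theta$ with the centre of $v$. We have $A(v_q)=qA(v)+1$. Also $v_q(\mathfrak a)=qv(\mathfrak a)$ for any finitely many ideals $\mathfrak a$ fixed in advance.

## 3. A local inequality

In §§3–4, $\Sigma\subset|mH|$ is a mobile pencil and $M=\frac1m\Sigma$. The following variant of the $8n^2$-inequality records the multiplicities of the system itself.

**Lemma 3.1.** *Suppose that $\operatorname{mult}_bM^2\le1$ and that $(X,\frac{25}{12}M)$ is not log canonical at $b$. Then the exceptional divisor of the blow-up of $b$ contains a linear subspace $P$ of codimension two such that*
$$\operatorname{mult}_bM+\operatorname{mult}_P\widetilde M>\tfrac32 ,$$
*where $\widetilde M$ is the strict transform.*

*Proof.* Put $\lambda=25/12$. Let $V$ be a general three-dimensional linear section of $X$ through $b$. By inversion of adjunction, $(V,\lambda M|_V)$ is not log canonical at $b$, so its minimal log discrepancy at $b$ is $-\infty$. Choose a valuation $v$ over $V$ with centre $b$ and $\lambda v(M|_V)>A(v)$.

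Apply (F3). We have $\nu_1^2\le z_1\le1$. The blow-up of $b$ has log discrepancy $3>\lambda\nu_1$, so $r\ge2$. By (1),
$$\lambda\sum p_i\nu_i>S+S_0\ge\sum p_i(1+\nu_i^2).$$
Since $\lambda\nu-1-\nu^2=\frac7{12}(\nu-\frac34)-(\nu-\frac34)^2$, we obtain $\sum p_i(\nu_i-\frac34)>0$. If $\nu_2\le\frac34$, this sum is at most $p_1(\nu_1+\nu_2-\frac32)$, because $p_1\le\sum_{i\ge2}p_i$. If $\nu_2>\frac34$, then also $\nu_1>\frac34$. In both cases
$$\nu_1+\nu_2>\tfrac32 .$$

We claim that $r_0\ge2$ and $z_2>\frac12$. Otherwise $\sum_{i\le r_0}p_iz_i\le(p_1+S_0)/2$. We also have $p_1\le\min(S_0,S/2)\le(S+S_0)/3$. So (1) would give
$$v(M|_V)^2\le\tfrac12S(p_1+S_0)\le\tfrac18(S+S_0+p_1)^2\le\tfrac29a(v)^2 .$$
This is impossible, since $\lambda^2<9/2$.

Thus $B_1$ is a point, and it has coefficient greater than $\frac12$ in the projectivised tangent cone of the cycle $M^2|_V$. That zero-cycle is a general plane section of the projectivised tangent cone of $M^2$, which is an effective cycle of codimension two and degree at most one. So $B_1$ lies on a component $P$ with coefficient greater than $\frac12$, and $P$ must have degree one.

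By generality, the strict transform of $V$ meets $P$ transversally at a general point. Hence $\nu_1=\operatorname{mult}_bM$ and $\nu_2=\operatorname{mult}_P\widetilde M$. ∎

## 4. From infinitely near subspaces to a linear section

Fix $\rho\ge1$, and let $l$ be a line tangent to $X$ at $b$. Call $(b,l)$ *$\rho$-heavy* if every member of $\Sigma$ has order greater than $\rho m$ on every smooth arc in $X$ through $b$ with tangent $l$. This is a closed condition: it depends on jets of bounded order, and the projection from smooth jets to tangent directions is open.

A *$\rho$-heavy plane at $b$* is a linear space $\Pi$ of dimension $n-2$, with $b\in\Pi\subset T_bX$, in which all lines through $b$ are $\rho$-heavy. The subspace $P$ of Lemma 3.1 defines a $\frac32$-heavy plane.

**Proposition 4.1.** *Let $B\subset X$ be a subvariety of dimension $\beta\ge2k+2$ whose general point has a $\rho$-heavy plane. Then there is a linear subspace $\Lambda\supset B$ of codimension two such that $\Lambda\cap T_bX$ is a $\rho$-heavy plane for general $b\in B$.*

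*Proof.* Choose an irreducible projective family $\mathcal B$ of pairs $(b,\Pi)$, with $\Pi$ a $\rho$-heavy plane at $b$, which maps generically finitely onto $B$. Let $W\subset\mathbb P$ be the union of these planes. It is closed and irreducible.

*Step 1: $W\cap X\subset\operatorname{Bs}\Sigma$.* This is a version of Pukhlikov's cone technique.

Let $\mathcal G$ be the variety of pairs $(b,l)$ with $b\in l\subset\Pi$ for some $(b,\Pi)\in\mathcal B$. It is irreducible of dimension $\beta+n-3$. Let $\mathcal U\to\mathcal G$ be the universal line, $\sigma\subset\mathcal U$ the section given by $b$, and $\mathrm{ev}\colon\mathcal U\to W$ the evaluation map.

Suppose that some equation $f$ of a member of $\Sigma$ does not vanish identically on a component $Y$ of $\mathrm{ev}^{-1}(X)$. Near a point of $B$, choose a holomorphic retraction $\phi$ of $\mathbb P$ onto $X$. For nearby $(b,l)\in\mathcal G$, the arc $\phi(l)$ is smooth and has tangent $l$ at $b$. So $f\circ\phi\circ\mathrm{ev}$ is divisible by the $(m+1)$-th power of a local equation of $\sigma$. Consequently
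$$mH\cdot C\ge(m+1)\,\sigma\cdot C \tag{2}$$
for every irreducible curve $C\subset Y$ on which $f$ is not identically zero. We contradict (2) by finding such a curve with $H\cdot C=\sigma\cdot C>0$.

Let $\mathcal G_0\subset\mathcal G$ be the image of $Y$, and let $\mathcal U_0$ be the universal line over $\mathcal G_0$. If $Y=\mathcal U_0$, take a general fibre for $C$.

Otherwise $Y\to\mathcal G_0$ is generically finite, $\mathrm{ev}(\mathcal U_0)\not\subset X$, and
$$\dim\mathcal U_0=\dim Y+1\ge\beta+n-1-k>n+k .$$
So $\mathrm{ev}|_{\mathcal U_0}$ has positive-dimensional fibres. Hence a general point $g\in\mathcal G_0$ lies on an irreducible complete curve $\Gamma\subset\mathcal G_0$ whose lines all pass through one point $q\notin X$.

On the ruled surface over $\Gamma$, the class $H-\sigma$ is pulled back from $\Gamma$. It has degree zero on the section defined by $q$, since that section is contracted by $\mathrm{ev}$ and is disjoint from $\sigma$. So $H\equiv\sigma$ on this surface.

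As $g$ is general, $Y\to\mathcal G_0$ is finite and étale near $g$, and $f$ is non-zero at the points of $Y$ over $g$. Let $C\subset Y$ be an irreducible curve through such a point which dominates $\Gamma$. Then $H\cdot C=\sigma\cdot C$.

If this number were zero, $\mathrm{ev}(C)$ would be a point of $X$, and all lines of $\Gamma$ would equal the line joining it to $q$. That line meets $X$ in finitely many points, so it occurs in only finitely many pairs $(b,l)$. This is impossible, as $\Gamma$ is a curve. Step 1 follows.

*Step 2: $W$ is linear of codimension two.* Since $\Sigma$ is mobile, Step 1 gives $c:=\operatorname{codim}_{\mathbb P}W\ge2$. Let $q\in W$ be general and put $\Lambda=T_qW$. Every plane of the family passing through $q$ lies in $\Lambda$.

The incidence variety of triples $(b,\Pi,q)$ has dimension $\beta+n-2$, and $\mathcal B\to B$ is generically finite. So the points $b$ that have a plane of the family through $q$ form a closed set $B_q$ with
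$$\dim B_q\ge\beta+n-2-(n+k-c)\ge k+c .$$

Take any $u\in\Lambda$. The condition $u\in T_bX$ is given by $k$ homogeneous equations in $b$, so it holds on a subset of $B_q$ of dimension at least $c$. By (F1), this subset contains a point $b$ at which $\Lambda$ is transversal to $X$.

At this point $\Lambda\cap T_bX$ has dimension $n-c$, and it contains an $(n-2)$-dimensional plane $\Pi$ of the family. Hence $c=2$ and $u\in\Pi\subset W$. Thus $W=\Lambda$. Finally, $\Lambda$ is transversal to $X$ at a general point of $B$, and there $\Pi=\Lambda\cap T_bX$. ∎

**Proposition 4.2.** *Suppose that $\operatorname{mult}_{X_\Lambda}M\le\frac12$ for every $\Lambda$ of codimension two. Then:*

1. *$\operatorname{mult}_BM\le\frac12$ for every subvariety $B\subset X$ of codimension two;*
2. *$(X,\frac{25}{12}M)$ is log canonical outside a set of dimension at most $3k$.*

*Proof.* (1) Suppose $\operatorname{mult}_BM>\frac12$. An arc tangent to $B$ at a smooth point $b$ has contact at least two with $B$. So $T_bB$ is a $1$-heavy plane. Proposition 4.1 gives $B=X_\Lambda$, contrary to the hypothesis.

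(2) Suppose that the non-log-canonical locus has a component $B$ of dimension at least $3k+1\ge2k+2$. By (F2) and Lemma 3.1, its general point $b$ has a $\frac32$-heavy plane. By Proposition 4.1, there is $\Lambda$ such that $B\subset X_\Lambda$ and $T_bX_\Lambda$ is $\frac32$-heavy for general $b\in B$. Put $\mu=\operatorname{mult}_{X_\Lambda}M\le\frac12$.

Restrict a general $D\in\Sigma$ to a general hyperplane section $F\supset X_\Lambda$. Then
$$D|_F=m\mu X_\Lambda+D',\qquad X_\Lambda\not\subset D',\qquad D'\sim m(1-\mu)H .$$
The cycle $D'|_{X_\Lambda}$ has class $m(1-\mu)H^3$ on $X$. By (F2), its multiplicity at a general $b\in B$ is at most $m(1-\mu)$.

Both $F$ and $X_\Lambda$ are smooth at $b$. Choose local coordinates $(y,u)$ on $F$ with $X_\Lambda=\{y=0\}$, and consider the arcs $s\mapsto(\theta s^2,su_0)$ with $u_0$ general. The order of $D'$ on this arc is at most $m(1-\mu)$ for $\theta=0$, hence also for general $\theta$. For general $\theta$, the order of $D$ is therefore at most
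$$2m\mu+m(1-\mu)\le\tfrac32m .$$
The arc is smooth and tangent to $X_\Lambda$, so this contradicts heaviness. ∎

## 5. Counting sections

Fix the constants
$$j=10k,\quad \gamma=\frac{10}{399},\quad\eta=\frac1{35},\quad Q=\binom{n+4k+1}{3k+1},\quad R=\frac1n\binom{n-1+j}{j}.$$
Then
$$\frac j{n-1}\le\gamma<\eta,\qquad \frac{1+\gamma}{1+\eta}<\frac{293}{294}.$$
For $i\le3k+1$, the space of sections of $iH$ on $X$, or on a hyperplane section, has dimension at most $Q$.

**Lemma 5.1.** *Let $\mathcal D$ be a coherent sheaf whose support is projective, of dimension at most $3k$, and polarised by $H$. Suppose that $\mathcal D(i)$ has no higher cohomology for $i\ge1$. Suppose also that $h^0(\mathcal D(i))\le eQ$ for $1\le i\le3k+1$, where $e>0$. Then $h^0(\mathcal D(j))<eR/294$.*

*Proof.* For $i\ge1$, the function $h^0(\mathcal D(i))$ is a polynomial of degree at most $3k$. Newton's interpolation formula gives
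$$h^0(\mathcal D(j))\le\sum_{s=0}^{3k}\binom{j-1}{s}2^seQ\le3^{j-1}eQ .$$
Put $\xi=n/k\ge400$. Then $((\xi-1)/10)^6>98\cdot3^{10}\xi$, so
$$nR\ge\binom{n+9k}{10k}\ge\Big(\frac{\xi-1}{10}\Big)^{6k}\binom{n+9k}{4k}>(98\xi)^k3^{j}Q\ge98n\,3^jQ .$$
Thus $R>294\cdot3^{j-1}Q$. ∎

The next lemma uses degeneration to monomial ideals, as in [dFEM, Z], and the cyclic averaging of exponents found in [K2]. The function $t$ is included for use in §6.

**Lemma 5.2.** *Let $v$ be a valuation over $X$, and let $t\in\mathbb C(X)^*$ satisfy $v(t)>0$. There are at least $R$ sections $g_\alpha\in H^0(X,jH)$ such that*
$$v\Big(\sum c_\alpha(t)g_\alpha\Big)\le\gamma A(v)$$
*whenever the polynomials $c_\alpha$ do not all vanish at $0$.*

*Proof.* Choose affine linear functions $u_1,\dots,u_n$ that give étale coordinates on $X$ at the generic point of the centre of $v=\operatorname{ord}_G$. As a logarithmic form along $G$, the form $du_1\wedge\dots\wedge du_n$ has order $A(v)$.

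Write $dt/t=\sum h_i\,du_i$. The left side has non-zero residue along $G$, so some $v(h_i)\le0$, say for $i=n$. Then
$$\frac{dt}t\wedge du_1\wedge\dots\wedge du_{n-1}$$
is non-zero and has logarithmic order at most $A(v)$. So $(t,u_1,\dots,u_{n-1})$ is a generically finite map to $\mathbb A^n$. The restriction of $v$ is a multiple of a divisorial valuation centred in $\{t=0\}$. Its log discrepancy for the pair $(\mathbb A^n,\{t=0\})$, scaled by the same multiple, is that logarithmic order.

Let
$$I=\{g\in\mathbb C[t,u_1,\dots,u_{n-1}]:v(g)>\gamma A(v)\},\qquad I_0=I|_{t=0}.$$
It suffices to find at least $R$ polynomials in $u_1,\dots,u_{n-1}$ of degree at most $j$ that are linearly independent modulo $I_0$. This is clear if $I_0=0$, so assume $I_0\ne0$.

The pair $(\mathbb A^n,\{t=0\}+I^{1/\gamma})$ is not log canonical at some point of $\{t=0\}$. By inversion of adjunction, $\operatorname{lct}(I_0)<1/\gamma$ at that point, which we take as the origin. By semicontinuity, the same holds for a monomial initial ideal $\operatorname{in}(I_0)$. By Howald's formula, there are non-negative weights on the $n-1$ variables, with sum one, for which every monomial of $\operatorname{in}(I_0)$ has weight greater than $\gamma$.

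Take a monomial of degree at most $j$ and permute its exponents cyclically. The average weight of the resulting monomials is at most $j/(n-1)\le\gamma$. So every cyclic orbit contains a monomial outside $\operatorname{in}(I_0)$. This gives at least $R$ monomials, and they are linearly independent modulo $I_0$. ∎

**Proposition 5.3.** *Let $M=\frac1m\Sigma$ with $\Sigma\subset|mH|$, and let $0<\lambda<3$. If $(X,\lambda M)$ is log canonical outside a set of dimension at most $3k$, then*
$$\lambda v(M)\le(1+\eta)A(v)\quad\text{for every valuation } v .$$

*Proof.* Suppose that $v$ violates the inequality. Decrease $\lambda$ slightly to a rational number, keeping the violation. For the multiplier ideal $J=\mathcal J(\lambda M)$, the sheaf $\mathcal D=\mathcal O_X/J$ now has support of dimension at most $3k$.

By Nadel vanishing, $J(i)$ has no higher cohomology for $i\ge1$, and the same is true of $\mathcal O_X(i)$. So Lemma 5.1 applies with $e=1$ and gives $h^0(\mathcal D(j))<R$.

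On the other hand, $v(J)>\lambda v(M)-A(v)>\gamma A(v)$. So the sections of Lemma 5.2, for any choice of $t$, are linearly independent in $H^0(\mathcal D(j))$. This is a contradiction. ∎

**Theorem 5.4.** *If $\Sigma\subset|mH|$ is mobile and $(X,\frac2m\Sigma)$ is not canonical, then $\operatorname{mult}_{X_\Lambda}\Sigma>m/2$ for some $\Lambda$ of codimension two.*

*Proof.* Suppose that there is no such $\Lambda$. Replacing $\Sigma$ by its square if necessary, assume $m\ge2$. Then replace $\Sigma$ by a general pencil in it. The pair remains non-canonical. There is still no such $\Lambda$, because a general member of the original system is smooth outside the original base locus. Put $M=\frac1m\Sigma$.

Let $v$ be an exceptional valuation. If $A(v)\ge80$, Propositions 4.2(2) and 5.3 give
$$2v(M)\le\tfrac{24}{25}\cdot\tfrac{36}{35}A(v)=\tfrac{864}{875}A(v)\le a(v).$$
If $A(v)<80$, the centre of $v$ has dimension greater than $n-80\ge2k$. When its codimension is at least three, (F2) and (F3) give $2v(M)\le a(v)$. When its codimension is two, Proposition 4.2(1) and (F3) give the same inequality. So $(X,2M)$ is canonical, a contradiction. ∎

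## 6. The pencil of hyperplane sections

Fix $\Lambda$. Let $X^+\subset X\times\mathbb P^1$ be the blow-up of $X_\Lambda$, with exceptional divisor $E$. The fibres $F_x$ of $X^+\to\mathbb P^1$ are the hyperplane sections containing $X_\Lambda$; write $F$ for their class.

The variety $X^+$ is a hypersurface in $X\times\mathbb P^1$, and by (F1) its singular locus has dimension at most one. So it is normal and locally factorial. We have
$$\operatorname{Pic}X^+=\mathbb ZH\oplus\mathbb ZF,\qquad E\sim H-F,\qquad K_{X^+}\sim-H-F .$$

Write $A^+(v)=A(v)-v(E)$ for the log discrepancy over $X^+$, and $a^+=A^+-1$. Twice the pencil of hyperplanes through $\Lambda$ is log canonical on $X$ outside $\operatorname{Sing}X_\Lambda$. So Proposition 5.3 gives $2v(E)\le(1+\eta)A(v)$. Hence
$$\tfrac{17}{35}A(v)\le A^+(v)\le A(v). \tag{3}$$
A valuation centred in $\operatorname{Sing}X^+$ has $A(v)\ge n-1$, and therefore $A^+(v)>1$. Thus $X^+$ is terminal, and $X^+\to\mathbb P^1$ is a Mori fibre space. In this section centres are taken on $X^+$.

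Let $N$ be $\frac1m$ times a mobile pencil in $|m(H+\tau F)|$, where $m>0$ and $\tau\in\mathbb Q$. As in Pukhlikov's method for fibre spaces [P2], split
$$N^2=Z_h+\sum_xZ_x,$$
where the components of $Z_h$ dominate $\mathbb P^1$ and $Z_x$ is supported in $F_x$. On $F_x$ we have $Z_x\sim_{\mathbb Q}\zeta_xH$ with $\zeta_x\ge0$. Intersecting with $H^{n-2}$ gives
$$\sum_x\zeta_x\le1+2\tau . \tag{4}$$

Let $B\subset F_x$ be a subvariety of dimension greater than $3k$. Both $F_x$ and $X^+$ are smooth at its generic point. View a general member of $N|_{F_x}$, and the cycles $Z_h\cdot F_x$ and $Z_x$, as cycles on $X$. They are rationally equivalent to $H^2$, $H^3$ and $\zeta_xH^2$ respectively. So (F2) gives
$$\operatorname{mult}_BN\le\operatorname{mult}_B(N|_{F_x})\le1,\qquad\operatorname{mult}_BZ_h\le1,\qquad\operatorname{mult}_BZ_x\le\zeta_x. \tag{5}$$

**Lemma 6.1.** *If the centre of $w$ lies in $F_x$ and has dimension greater than $3k$, then*
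$$w(N)\le A^+(w)-w(F_x),\qquad 2w(N)\le A^+(w)+\zeta_xw(F_x).$$

*Proof.* By (5), the pair $(F_x,N|_{F_x})$ is log canonical at the generic point of the centre. Inversion of adjunction gives the first inequality.

The second is trivial if the centre is $F_x$. Suppose that the centre has codimension at least three in $X^+$, and apply (F3). The strict transform of $Z_x$ can contain $B_{i-1}$ only if the strict transform of $F_x$ does. The sum of the corresponding $p_i$ is at most $w(F_x)$. Hence (1) and (5) give
$$w(N)^2\le S\big(S_0+\zeta_xw(F_x)\big)\le\tfrac14\big(a^+(w)+\zeta_xw(F_x)\big)^2 .$$
If the centre has codimension two, apply this to the valuations $w_q$ of (F5), with $\Theta\in|H|$, and divide by $q^2$. ∎

The next proposition extends such inequalities to all centres, with a small loss. Its proof compares two multiplier ideals that differ only along a small set.

**Proposition 6.2.** *Let $1\le\lambda\le\frac32$ and let $c\ge0$ be an integer. Suppose that*
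$$\lambda w(N)\le\max\{A^+(w),\,c\,w(F_x)\}$$
*for every $w$ whose centre lies in $F_x$ and has dimension greater than $3k$. Then every $v$ centred in $F_x$ satisfies*
$$\lambda v(N)\le A^+(v)+\eta A(v)+c\,v(F_x).$$

*Proof.* Work on the preimage $X_U$ of an affine line $U=\operatorname{Spec}\mathbb C[t]\subset\mathbb P^1$, where $x=\{t=0\}$. Suppose that $v$ violates the conclusion. Decrease $\lambda$ slightly to a rational number, keeping the violation. Every $w$ in the hypothesis then satisfies
$$\lambda w(N)<A^+(w)\quad\text{or}\quad\lambda w(N)\le c\,w(t). \tag{6}$$

*The ideals.* For an integer $e\ge0$, let $J_e$ be the sheaf of regular functions $g$ such that
$$w(g)+A^+(w)>\min\{\lambda w(N),\,e\,w(t)\}$$
for all $w$ whose centre meets the domain of $g$. Let $\mathfrak b$ be the base ideal of the pencil, and let $h$ be sufficiently divisible. Then $J_e$ is the multiplier ideal of
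$$\big(\mathfrak b^{h\lambda/m}+(t^{he})\big)^{1/h}.$$
The ideal in brackets becomes globally generated on $X_U$ after twisting by $h\lambda H$. Since $K_{X_U}\sim-H$, $\lambda<2$ and $U$ is affine, Nadel vanishing gives
$$H^s(X_U,J_e(i))=0\qquad(s>0,\ i\ge1). \tag{7}$$
From the definition, $t^c\in J_c$, and $t^{e-c}J_c\subset J_e\subset J_c$ for $e\ge c$.

Put
$$y=\lambda v(N)-c\,v(t)>A^+(v)+\eta A(v),\qquad e=c+\lceil y/v(t)\rceil,\qquad\mathcal D=J_c/J_e .$$

*Upper bound.* The sheaf $\mathcal D$ is killed by $t^{e-c}$. A valuation with $w(t)=0$ imposes no condition on either ideal. A valuation satisfying (6) imposes the same condition on both. Hence $\mathcal D$ is supported on a subset of $F_x$ of dimension at most $3k$.

By (7), for $i\ge1$ the sheaf $\mathcal D(i)$ has no higher cohomology, and $H^0(\mathcal D(i))$ is a quotient of $H^0(J_c(i))$. The latter is a free $\mathbb C[t]$-module of rank $h^0(F,iH)$. So $h^0(\mathcal D(i))\le(e-c)Q$ for $1\le i\le3k+1$. Lemma 5.1 gives
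$$h^0(\mathcal D(j))<(e-c)R/294 . \tag{8}$$

*Lower bound.* Put
$$\ell=1+\Big\lfloor\frac{y-A^+(v)-\gamma A(v)}{v(t)}\Big\rfloor .$$
Take the sections $g_\alpha$ of Lemma 5.2. The sections $t^{c+s}g_\alpha$, for $0\le s<\ell$, belong to $H^0(J_c(j))$. By that lemma, the value of $v$ on any non-trivial linear combination of them is at most
$$(c+\ell-1)v(t)+\gamma A(v)\le\lambda v(N)-A^+(v).$$
Since $e\,v(t)\ge\lambda v(N)$, no such combination is a section of $J_e(j)$. Thus
$$h^0(\mathcal D(j))\ge\ell R. \tag{9}$$

*Comparison.* As $A^+(v)\le A(v)$, we have
$$\frac{A^+(v)+\gamma A(v)}{y}<\frac{A^+(v)+\gamma A(v)}{A^+(v)+\eta A(v)}\le\frac{1+\gamma}{1+\eta}<\frac{293}{294}.$$
So $y/v(t)<294\ell$, and therefore $e-c\le294\ell$. Now (8) contradicts (9). ∎

**Theorem 6.3.** *Put $l_x=0$ if $\zeta_x\le14$, and $l_x=(3\zeta_x+1)/8$ otherwise. Then every valuation $v$ satisfies*
$$v(N)\le a^+(v)+\sum_xl_x\,v(F_x).$$
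*If $\tau>1$, then $\sum_xl_x<\tau-1$.*

*Proof.* We may assume that $v$ is exceptional over $X^+$. If $A(v)<280$, its centre meets some fibre in a set of dimension at least $n-280>3k$. By (5), $N$ has multiplicity at most one along the centre, and $X^+$ is smooth at its generic point. So $v(N)\le a^+(v)$ by (F3).

Assume now that $A(v)\ge280$. Then (3) gives
$$A^+(v)+\eta A(v)\le\tfrac{16}{15}a^+(v). \tag{10}$$

*Case 1: the centre lies in $F_x$ and $\zeta_x\le14$.* Add fourteen times the first inequality of Lemma 6.1 to the second. This gives $16w(N)\le15A^+(w)$. Proposition 6.2, with $\lambda=\frac{16}{15}$ and $c=0$, yields
$$\tfrac{16}{15}v(N)\le A^+(v)+\eta A(v). \tag{11}$$
By (10), $v(N)\le a^+(v)$.

*Case 2: the centre dominates $\mathbb P^1$.* Use (F5) with $\Theta$ a general fibre, for which $\zeta_x=0$. Inequality (11) holds for every $v_q$. Dividing by $q$ and letting $q\to\infty$ proves (11) for $v$. Again $v(N)\le a^+(v)$.

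*Case 3: the centre lies in $F_x$ and $\zeta_x>14$.* By the first inequality of Lemma 6.1, Proposition 6.2 applies with $(\lambda,c)=(1,0)$. The second inequality gives
$$\tfrac32w(N)\le\tfrac34A^+(w)+\tfrac14\cdot3\zeta_xw(F_x),$$
so the proposition also applies with $(\lambda,c)=(\frac32,\lceil3\zeta_x\rceil)$. Using (10), we get
$$v(N)\le\tfrac{16}{15}a^+(v),\qquad\tfrac32v(N)\le\tfrac{16}{15}a^+(v)+(3\zeta_x+1)v(F_x).$$
Multiply these by $\frac{13}{16}$ and $\frac18$ respectively, and add. The result is $v(N)\le a^+(v)+l_xv(F_x)$.

The last assertion is clear if all $l_x$ vanish. Otherwise, each non-zero $l_x$ is less than $(\zeta_x-3)/2$, because $\zeta_x>13$. By (4),
$$\sum l_x<\tfrac12\Big(\sum\zeta_x-3\Big)\le\tau-1. \qquad∎$$

## 7. Proof of the Main Theorem

Let $\Sigma\subset|mH|$ be mobile, with $(X,\frac2m\Sigma)$ not canonical. Theorem 5.4 gives $\Lambda$ with $\mu=\frac1m\operatorname{mult}_{X_\Lambda}\Sigma>\frac12$, and $\mu\le1$ by (F2). The strict transform on $X^+$ is a mobile system
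$$\Sigma^+\subset|m(1-\mu)H+m\mu F|.$$
Let $Y\to X^+$ be a smooth model resolving $\Sigma^+$, and let $L$ be the free part of the pull-back. We claim that one of the following holds.

**(a)** $\Sigma$ is composed with the pencil $\pi_\Lambda$.

**(b)** For some $m'>0$, the divisor $K_Y+\frac1{m'}L$ has Iitaka dimension at least one, and $K_Y+sL$ is not pseudo-effective for $s<\frac1{m'}$.

If $\mu=1$, then (a) holds. Otherwise put $m'=m(1-\mu)$ and $\tau=\mu/(1-\mu)>1$. We have
$$K_Y+\tfrac1{m'}L\sim_{\mathbb Q}\Big(\tau-1-\sum l_x\Big)F+\sum_G\Big(a^+(G)-\tfrac1{m'}\operatorname{ord}_G\Sigma^++\sum_xl_x\operatorname{ord}_GF_x\Big)G .$$
Here $G$ runs over the prime divisors of $Y$, and the $l_x$ come from Theorem 6.3 applied to a general pencil in $\Sigma^+$. Orders of $\Sigma^+$ are at most those of the pencil. So the coefficient of $F$ is positive and the second sum is effective. For $s<1/m'$, the push-forward of $K_Y+sL$ to $X^+$ is a negative multiple of $H$ on the general fibre. This proves (b).

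**Part 1.** We may assume that $T$ is projective. Let $\Sigma$ be the mobile system obtained by pulling back a very ample system on $T$. On any smooth model $Y$ resolving $f$, the divisor $K_Y+sL$ restricts to the canonical class of the general fibre. So it is not $\mathbb Q$-linearly equivalent to an effective divisor for any rational $s$.

Taking $s=2/m$ shows that $(X,\frac2m\Sigma)$ is not canonical. Alternative (b) is also excluded, so (a) holds. Thus $\mathbb C(T)$ is a subfield of finite index in $\pi_\Lambda^*\mathbb C(\mathbb P^1)$. The general fibre of $f$ is irreducible, so the two fields are equal.

**Part 2.** Suppose that $T$ is a point and $\chi$ is not an isomorphism. Let $\Sigma$ be the transform of a very ample system $|-m_0K_{X'}|$. By (F4), the dichotomy above applies. Since $\Sigma$ defines a birational map, (a) is impossible.

As $X'$ is terminal, $K_Y+\frac1{m_0}L$ is $\mathbb Q$-linearly equivalent to an effective divisor exceptional over $X'$. So it has Iitaka dimension zero. Moreover, $K_Y+sL$ is not pseudo-effective for $s<1/m_0$. Comparing thresholds in (b) gives $m'=m_0$, and the Iitaka dimensions then disagree. Hence $\chi$ is an isomorphism.

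If $\dim T>0$, Part 1 identifies $X\dashrightarrow T$ with some $\pi_\Lambda$. The generic fibre of $X^+\to\mathbb P^1$ is a terminal factorial Fano variety with Picard group $\mathbb ZH$ and canonical class $-H$. Every mobile system on it extends to a mobile system on $X^+$. Apply Theorem 6.3 to a general pencil in the extension, and to valuations whose centres dominate $\mathbb P^1$. It shows that every anticanonically normalised mobile system on the generic fibre is canonical. By (F4), $\chi$ is an isomorphism on generic fibres. ∎
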